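\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\xx}{\mathfrak{x}}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\sign}{sign}

\title{Hopf's problem for multilinear maps}
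\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hopf's problem asks for the smallest target dimension of a real bilinear map without zero divisors. We solve its multilinear version asymptotically for every fixed number $k$ of factors: the smallest $N$ that admits a nonsingular $k$-linear map $(\R^n)^k\to\R^N$ is $kn-O_k(\log n)$. The asymptotic value $kn$ persists up to $k=(1-o(1))\log_2 n$. In the other direction, we use pure spinors to show that dimension $n^2/4+2$ suffices for any number of factors.

The lower bound is a Borsuk--Ulam theorem for continuous maps that are odd in each variable. It implies that $k$ hyperplanes can simultaneously bisect any $kd-O_k(\log d)$ masses in $\R^d$, which is the number conjectured by Langerman up to a logarithmic error. We also give an application to typical ranks of real tensors of higher order.
\end{abstract}

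\maketitle

\section{Introduction}

Deciding when a system of real multilinear equations must have a nontrivial real solution is a problem that appears in the study of division algebras, sums of squares, and immersions of projective spaces \cite{Sha00}. Over the complex numbers a dimension count gives the answer. Over the reals, already the bilinear case, raised by Hopf \cite{Hop41}, is known only up to a logarithmic error. This paper treats an arbitrary number of factors. All logarithms are to base $2$.

\begin{definition}\label{def_main}
A $k$-linear map $f\colon(\R^n)^k\to\R^N$ is \emph{nonsingular} if $f(v_1,\dots,v_k)\neq0$ whenever all $v_i$ are nonzero. We write $N(k,n)$ for the smallest $N$ for which such a map exists. A continuous map $S^{d_1}\times\dots\times S^{d_k}\to\R^N$ is \emph{multi-odd} if it changes sign whenever one of its arguments does.
\end{definition}

The complex analogue of $N(k,n)$ equals $k(n-1)+1$. Our main result says that the real and complex numbers are close when $n$ is large. We prove it in Section~\ref{sec:powers}.

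\begin{theorem}\label{thm_main}
For all $k,n\geq2$ we have
$$k(n-1)-6k^22^k\log(kn)\ <\ N(k,n)\ \leq\ k(n-1)+1 .$$
In particular, $N(k,n)=kn-O_k(\log n)$. Moreover, $N(k,n)=(1-o(1))kn$ as $n\to\infty$, uniformly for $2\le k\leq\log n-3\log\log n$.
\end{theorem}

The classical method of Hopf, Stiefel and Behrend \cite{Hop41,Sti41,Beh39} works modulo $2$. It gives $N(k,n)\geq 2^{\lceil\log n\rceil}$ and gains nothing from additional factors (see Section~\ref{sec:prelim}). For $k=2$, the estimate $N(2,n)=2n-O(\log n)$ is known from nonimmersion theorems for projective spaces, such as that of Davis \cite{Dav84}. For $k\geq3$ we are not aware of any earlier lower bound exceeding $2n$, so the leading coefficient was only known to lie between $2$ and $k$.

The lower bound does not use linearity. It follows from the next theorem, which also applies to systems of real forms of odd degree in each of $k$ groups of variables.

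\begin{theorem}\label{thm_BU}
Let $k\geq2$ and $d:=d_1+\dots+d_k\geq2$. If
$$N\leq d-6k^22^k\log d,$$
then every multi-odd map $S^{d_1}\times\dots\times S^{d_k}\to\R^N$ has a zero.
\end{theorem}

For fixed $k$ the logarithmic order of the error cannot be improved; see Remark~\ref{rem_sharp}. The idea of using Euler classes in complex cobordism for two factors is due to Astey \cite{Ast80} and Davis \cite{Dav84}. Davis \cite{Dav18} later applied it to a different Euler class on products of several projective spaces. To handle any number of factors, we combine the solution of the Conner--Floyd conjecture \cite{RW80,Mit84,JW85} with Drinfeld's ring of level structures \cite{Dri74}. This moves the question to a regular local ring, where a single leading monomial decides it.

The estimate $N(k,n)\sim kn$ must eventually fail as $k$ grows, because products of Hurwitz--Radon matrices show that $N(k,n)=O(2^{n/2})$ for all $k$. In Section~\ref{sec:spinors} we replace this exponential bound by a quadratic one.

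\begin{theorem}\label{thm_many}
As $n\to\infty$ we have
$$(1-o(1))\,n\log n\ \leq\ \max_{k}N(k,n)\ \leq\ \frac{n^2}{4}+2 .$$
The upper bound holds for every $n\ge 2$.
\end{theorem}

We do not determine the order of growth of this maximum. The behavior of $N(k,n)$ for $k$ much larger than $\log n$ remains open.

Theorem~\ref{thm_BU} also settles the asymptotic form of a mass partition problem. A \emph{mass} on $\R^d$ is a finite Borel measure that vanishes on hyperplanes. The hyperplanes defined by affine functions $h_1,\dots,h_k$ \emph{bisect} a mass $\mu$ if
$$\mu\{h_1\cdots h_k>0\}=\mu\{h_1\cdots h_k<0\}.$$
Let $B(k,d)$ be the largest $N$ such that any $N$ masses on $\R^d$ can be bisected simultaneously by at most $k$ hyperplanes.

\begin{theorem}\label{thm_bisect}
For $k\geq2$ and $d\geq1$ we have
$$\big\lfloor kd-6k^22^k\log(kd)\big\rfloor\ \leq\ B(k,d)\ \leq\ kd .$$
\end{theorem}

Langerman conjectured the value $kd$; see Barba, Pilz and Schnider \cite{BPS19}, who proved the case $k=d=2$. Hubard and Karasev \cite{HK20} proved it when $d$ is a power of two. For odd $k$, the bound $B(k,d)\geq d+(k-1)2^{\lfloor\log d\rfloor}$ was obtained in \cite{BBKK22}. When $d$ is slightly smaller than a power of two, that bound is only about $(k+1)d/2$.

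We prove Theorem~\ref{thm_bisect} in Section~\ref{sec:applications}. There we also describe what our bounds say about typical ranks of real tensors of the format $n\times\dots\times n\times\ell$.

\bigskip
\section{Preliminaries on Nonsingular Maps}\label{sec:prelim}

Let $\Sigma\subset\RP^{n^k-1}$ be the Segre variety of rank-one tensors in $(\R^n)^{\otimes k}$, and let $\Sigma^\C$ be its complexification. Both are smooth of dimension $k(n-1)$. A $k$-linear map is the same as a linear map on $(\R^n)^{\otimes k}$, and it is nonsingular exactly when the kernel of that linear map avoids $\Sigma$. Hence
\begin{equation}\label{eq_segre}
N(k,n)=\min\{\operatorname{codim}L\mid L\subset(\R^n)^{\otimes k}\text{ is a subspace without rank-one tensors}\}.
\end{equation}
Such subspaces are called completely entangled; see \cite{Par04} for the complex case.

Fixing one argument, or restricting the arguments to subspaces, shows that $N(k,n)$ is nondecreasing in $k$ and in $n$. Multiplication of $k$ polynomials of degree less than $n$ gives
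\begin{equation}\label{eq_poly}
N(k,n)\leq k(n-1)+1 .
\end{equation}
There is a second classical construction. Suppose that $v\mapsto M(v)$ is a linear map from $\R^n$ to real $N\times N$ matrices such that $M(v)$ is invertible for $v\neq0$. Then $M(v_1)\cdots M(v_k)w$ is nonsingular for any fixed $w\neq0$. The smallest possible $N$ is given by the Hurwitz--Radon numbers and has order $2^{n/2}$ \cite{Sha00}.

For lower bounds, let $\xi_i$ be the tautological line bundle of the $i$-th factor of $\RP^{d_1}\times\dots\times\RP^{d_k}$. Multi-odd maps to $\R^N$ are the same as sections of
\begin{equation}\label{eq_bundle}
(\xi_1\otimes\dots\otimes\xi_k)^{\oplus N}.
\end{equation}
The top Stiefel--Whitney class of this bundle is $(w_1+\dots+w_k)^N$, where $w_i$ is the first Stiefel--Whitney class of $\xi_i$. If all $d_i$ equal $n-1$, this class vanishes as soon as $N$ reaches a power of two that is at least $n$, whatever the value of $k$. Table~\ref{table_bounds} compares these classical bounds with the construction of Section~\ref{sec:spinors}.

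\begin{table}[ht]
\centering
\begin{tabular}{lrrrrrr}
\hline
$n$ & 8 & 9 & 10 & 12 & 16 & 32\\
\hline
Stiefel--Whitney lower bound & 8 & 16 & 16 & 16 & 16 & 32\\
Hurwitz--Radon upper bound & 8 & 16 & 32 & 64 & 128 & 32768\\
Upper bound of Proposition~\ref{prop_spinor} & 14 & 22 & 22 & 32 & 58 & 242\\
\hline
\end{tabular}
\medskip
\caption{Bounds on $N(k,n)$ that hold for every $k\geq2$.}
\label{table_bounds}
\end{table}

We write $\alpha(a)$ for the number of ones in the binary expansion of $a$, and $\nu$ for the $2$-adic valuation. For $M=a_1+\dots+a_k$, Legendre's formula $\nu(a!)=a-\alpha(a)$ gives
\begin{equation}\label{eq_legendre}
\nu\Big(\frac{M!}{a_1!\cdots a_k!}\Big)=\alpha(a_1)+\dots+\alpha(a_k)-\alpha(M).
\end{equation}

Finally, we state the main topological input. Let $BP$ be the Brown--Peterson spectrum at the prime $2$, with $BP_*=\Z_{(2)}[v_1,v_2,\dots]$. Put $G:=(\Z/2)^k$, so that $BG=(\RP^\infty)^k$. The \emph{toral class} $\tau\in BP_k(BG)$ is the $k$-fold external product of the class of $\RP^1\subset\RP^\infty$, which is the generator of $BP_1(\RP^\infty)=\Z/2$.

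\begin{theorem}[The Conner--Floyd conjecture {\cite{RW80,Mit84,JW85}}]\label{thm_CF}
The annihilator of $\tau$ in $BP_*$ is the ideal $I_k=(2,v_1,\dots,v_{k-1})$.
\end{theorem}

The first proof, by Ravenel and Wilson, is for odd primes. For the prime $2$ see Mitchell \cite{Mit84} and Johnson and Wilson \cite{JW85}.

\bigskip
\section{Cobordism obstructions for multi-odd maps}

Throughout this section $k\geq1$ is fixed. We use Morava $E$-theory of height $k$ at the prime $2$, with coefficients
$$E_*=A[u^{\pm1}],\qquad A:=\Z_2[[u_1,\dots,u_{k-1}]],\qquad \deg u=2 .$$
It is the Landweber exact theory defined by $v_i\mapsto u_iu^{2^i-1}$ for $i\leq k$, where $u_k:=1$, and $v_i\mapsto0$ for $i>k$. Thus $E_*(X)=E_*\otimes_{BP_*}BP_*(X)$, and the functor $E_*\otimes_{BP_*}(-)$ is exact on $BP_*BP$-comodules \cite{Lan76}.

We multiply Euler classes of complex line bundles by $u$, so that they lie in $E^0$. The formal group law $F$ of $E$ is then defined over $A$. Its $2$-series is $[2](t)=2t+\cdots$, and it satisfies
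\begin{equation}\label{eq_2series}
[2](t)\equiv u_it^{2^i} \mod (2,u_1,\dots,u_{i-1},t^{2^i+1})\qquad\text{for }1\leq i\leq k .
\end{equation}
By Weierstrass preparation, $[2](t)$ is a unit of $A[[t]]$ times a distinguished polynomial $P(t)$ of degree $2^k$.

Let $L_i:=\xi_i\otimes\C$, and let $x_i\in E^0(BG)$ be its Euler class. By \cite[Section 5]{HKR00},
$$R:=E^0(BG)=A[[x_1,\dots,x_k]]/([2](x_1),\dots,[2](x_k)),$$
and this ring is finite and free over $A$. For $I\subset\{1,\dots,k\}$ let $x_I\in R$ be the formal sum of the $x_i$ with $i\in I$. This is the Euler class of $\bigotimes_{i\in I}L_i$. We put
$$y:=x_{\{1,\dots,k\}}\qquad\text{and}\qquad\theta:=\prod_{I\neq\emptyset}x_I .$$
For a vector $b$ of positive integers, $(x^b)$ denotes the ideal $(x_1^{b_1},\dots,x_k^{b_k})$.

\subsection{Level Structures}
Let $J\subset R$ be the ideal generated by the coefficients of the polynomial $P(t)-\prod_I(t-x_I)$, where $I$ runs over all $2^k$ subsets. The quotient $D:=R/J$ is Drinfeld's ring of level structures. We denote its maximal ideal by $\mm$. The next lemma is due to Drinfeld \cite[Section 4]{Dri74}, and we include the short argument.

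\begin{lemma}\label{lem_drinfeld}
The ring $D$ is a regular local ring of dimension $k$ with residue field $\F_2$, and $\mm=(x_1,\dots,x_k)$. In $D$, the element $2$ is a unit multiple of $\theta$.
\end{lemma}

\begin{proof}
Over $D/(x_1,\dots,x_k)$ we have $P(t)=t^{2^k}$. By \eqref{eq_2series}, the elements $2,u_1,\dots,u_{k-1}$ vanish in this ring. Hence it is a quotient of $\F_2$.

Let $A'$ be obtained from $A$ by adjoining the roots of $P$ in an algebraic closure of its fraction field. This is a domain that is finite over $A$, hence a complete local ring, and the roots lie in its maximal ideal. They are distinct, because $[2]'(t)$ is $2$ times a unit of $A[[t]]$. Under $F$ they form an $\F_2$-vector space with $2^k$ elements. A basis of this space defines an $A$-algebra map $D\to A'$. So the finite map $A\to D$ is injective, and $\dim D=k$. By the first paragraph $\mm$ is generated by the $k$ elements $x_i$, so $D$ is regular.

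The last statement follows by comparing the coefficients of $t$ in $[2](t)$ and in $\prod_I(t-x_I)$.
\end{proof}

Let $\xx:=(x_1,\dots,x_k)\subset R$. For an $R$-module $Q$, the top local cohomology is
$$H^k_\xx(Q)=\varinjlim_b\ Q/(x^b)Q ,$$
where the transition map that raises $b_i$ by one is multiplication by $x_i$; see \cite[Section 3.5]{BH98}. This functor is right exact and does not depend on the chosen $k$ generators of $\xx$. We write $[r;b]$ for the class of $r\in Q/(x^b)Q$, and $\mathbf 1:=(1,\dots,1)$. The use of local cohomology and level structures to study $E_*(BG)$ goes back to Greenlees and Strickland \cite{GS99}. We need only the following.

\begin{lemma}\label{lem_local}
\leavevmode
\begin{enumerate}
\item For $r\in R$, we have $[r;b]=0$ in $H^k_\xx(R)$ if and only if the image of $r$ in $D$ lies in $(x^b)D$.
\item Every nonzero $R$-submodule of $H^k_\xx(R)$ contains $[1;\mathbf 1]$.
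\end{enumerate}
\end{lemma}

\begin{proof}
All $x_I$ are roots of $P$ in $R$. For $I\neq I'$, the difference $x_I-x_{I'}$ is a unit times the formal difference, which is $x_{I\triangle I'}$. So these differences are invertible in $R[1/\theta]$, and $P(t)=\prod_I(t-x_I)$ holds over that ring. It follows that a power of $\theta$ annihilates $J$. Hence $J$ has a finite filtration in which every quotient $Q$ is annihilated by some $x_I$ with $I\neq\emptyset$.

If $i\in I$, then $x_I$ and the $x_j$ with $j\neq i$ generate $\xx$. Computing with these generators gives $H^k_\xx(Q)=0$. By right exactness $H^k_\xx(J)=0$, and therefore
$$H^k_\xx(R)\cong H^k_\xx(D)=\varinjlim_b\ D/(x^b)D .$$

By Lemma~\ref{lem_drinfeld}, the $x_i$ form a regular system of parameters of $D$. So the transition maps on the right are injective, which proves (1). Each ring $D/(x^b)D$ is an Artinian complete intersection, so it has a unique minimal nonzero ideal. This ideal must be the image of $D/(x^{\mathbf 1})D=\F_2$, which proves (2).
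\end{proof}

\subsection{From Maps to Ideals}
We now show that the Euler class of \eqref{eq_bundle} can be tested in $D$.

\begin{proposition}\label{prop_ideal}
Suppose that there is a multi-odd map $S^{2b_1-1}\times\dots\times S^{2b_k-1}\to\R^{2t}$ without zeros. Then $y^t\in(x^b)D$.
\end{proposition}

\begin{proof}
Let $X_b:=\RP^{2b_1-1}\times\dots\times\RP^{2b_k-1}\subset BG$. We view $S^{2b_i-1}$ as the unit sphere of $\C^{b_i}$. The tangent bundle of the $i$-th factor is then stably $L_i^{\oplus b_i}$, so $X_b$ is a stably complex manifold. Let $z_b\in E_k(BG)$ be the image of its fundamental class, multiplied by $u^{k-b_1-\dots-b_k}$.

The last coordinate of $\C^{b_i}$ is a transversal section of $L_i$ over $X_b$. Its zero set is $X_{b-e_i}$ if $b_i\geq2$, where $e_i$ is the $i$-th unit vector, and it is empty if $b_i=1$. Therefore the cap products are
$$x_i\frown z_b=\begin{cases}z_{b-e_i},&\text{if }b_i\geq2,\\ 0,&\text{if }b_i=1.\end{cases}$$
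Consequently there is a well-defined $R$-linear map
$$\rho\colon H^k_\xx(R)\to E_k(BG),\qquad [r;b]\mapsto r\frown z_b .$$

We claim that $\rho$ is injective. By Lemma~\ref{lem_local}(2), it suffices to show that $z_{\mathbf 1}\neq0$. This class is the image of the toral class $\tau$. Since $\tau$ is an external product of Hurewicz images of stable homotopy classes, it is a primitive element of the comodule $BP_*(BG)$. By Theorem~\ref{thm_CF}, it defines an injective comodule map $BP_*/I_k\to BP_*(BG)$ of degree $k$. By Landweber exactness, the induced map
$$\F_2[u^{\pm1}]=E_*/I_kE_*\to E_*(BG)$$
is injective. It sends $1$ to $z_{\mathbf 1}$, which proves the claim.

A multi-odd map to $\R^{2t}=\C^t$ without zeros is a nowhere vanishing section of $(L_1\otimes\dots\otimes L_k)^{\oplus t}$ over $X_b$. So $y^t$ restricts to zero on $X_b$, and $\rho[y^t;b]=y^t\frown z_b=0$. By the claim $[y^t;b]=0$, and Lemma~\ref{lem_local}(1) finishes the proof.
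\end{proof}

\subsection{Powers of a Formal Sum}\label{sec:powers}
It remains to find large exponents $t$ with $y^t\notin(x^b)D$. By Lemma~\ref{lem_drinfeld}, the graded ring $\bigoplus_r\mm^r/\mm^{r+1}$ is the polynomial ring $\F_2[T_1,\dots,T_k]$, where $T_i$ is the class of $x_i$. Every nonzero $g\in D$ has an initial form $\ini(g)$ in this ring, and initial forms are multiplicative. Since $x_I\equiv\sum_{i\in I}x_i$ modulo $\mm^2$, we get
\begin{equation}\label{eq_in2}
\ini(2)=\prod_{I\neq\emptyset}\ \sum_{i\in I}T_i .
\end{equation}
This form has degree $2^k-1$. In the lexicographic order with $T_k>\dots>T_1$, its leading monomial is $\prod_iT_i^{2^{i-1}}$, because exactly $2^{i-1}$ subsets have largest element $i$.

\begin{lemma}\label{lem_initial}
If $0\neq g\in(x^b)D$, then $\ini(g)\in(T_1^{b_1},\dots,T_k^{b_k})$.
\end{lemma}

\begin{proof}
Let $K_r\subset D$ be the ideal generated by the monomials $x_1^{c_1}\cdots x_k^{c_k}$ of degree at least $r$ with $c_i\geq b_i$ for some $i$. Then $K_0=(x^b)D$, $K_r\subset\mm^r$ and $\mm K_r\subset K_{r+1}$. Take the largest $r$ with $g\in K_r$. The $\F_2$-vector space $K_r/K_{r+1}$ is spanned by the generators of degree exactly $r$. So, modulo $\mm^{r+1}$, the element $g$ is a nonempty sum of distinct monomials of this kind. The corresponding sum in the $T_i$ is $\ini(g)$.
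\end{proof}

The following is the explicit form of our Borsuk--Ulam theorem.

\begin{proposition}\label{prop_explicit}
Let $a_1,\dots,a_k$ be nonnegative integers, and put
$$M:=\sum_ia_i,\qquad s:=\sum_i\alpha(a_i)-\alpha(M),\qquad e:=2^k-1,\qquad b_i:=a_i+2^{i-1}s+1 .$$
Assume that $M>es$ and that all $a_i$ are divisible by a power of two $q>es$. Then every multi-odd map $S^{2b_1-1}\times\dots\times S^{2b_k-1}\to\R^{2(M-es)}$ has a zero.
\end{proposition}

\begin{proof}
Let $\lambda:=x_1+\dots+x_k\in D$ be the ordinary sum. We first expand $\lambda^M$ modulo $(x^b)$. The exponent vectors that remain have the form $a+\delta$ with $\sum_i\delta_i=0$ and $\delta_i\leq2^{i-1}s$. The positive entries of $\delta$ sum to at most $es$, so $|\delta_i|\leq es<q$ for all $i$.

If $\delta_i>0$, then $\alpha(a_i+\delta_i)=\alpha(a_i)+\alpha(\delta_i)>\alpha(a_i)$. If $\delta_i<0$, then $a_i\geq q$ and
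$$\alpha(a_i+\delta_i)=\alpha(a_i-q)+\alpha(q+\delta_i)\geq(\alpha(a_i)-1)+1=\alpha(a_i).$$
A nonzero $\delta$ has a positive entry. So by \eqref{eq_legendre}, the multinomial coefficient has valuation $s$ for $\delta=0$ and valuation at least $s+1$ otherwise. Since $2\in\mm^e$, we obtain
\begin{equation}\label{eq_lambda}
\lambda^M\equiv 2^s\,x_1^{a_1}\cdots x_k^{a_k}\mod (x^b)D+\mm^{M+es+1}.
\end{equation}

Suppose that there is a multi-odd map without zeros. Proposition~\ref{prop_ideal} gives $y^{M-es}\in(x^b)D$. Write $\lambda=y+\varepsilon$ with $\varepsilon\in\mm^2$, so that
$$\lambda^M=\sum_{j=0}^M\binom Mj\,y^{M-j}\varepsilon^j .$$
The terms with $j\leq es$ lie in $(x^b)D$. The terms with $j>es$ lie in $\mm^{M+j}\subset\mm^{M+es+1}$. Together with \eqref{eq_lambda}, this shows that $2^sx_1^{a_1}\cdots x_k^{a_k}$ is congruent modulo $\mm^{M+es+1}$ to some $g\in(x^b)D$.

The initial form of $2^sx_1^{a_1}\cdots x_k^{a_k}$ has degree $M+es$. Hence $g\neq0$ and
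$$\ini(g)=\ini(2)^s\,T_1^{a_1}\cdots T_k^{a_k}.$$
By \eqref{eq_in2}, the leading monomial of this form is $T_1^{b_1-1}\cdots T_k^{b_k-1}$. This contradicts Lemma~\ref{lem_initial}.
\end{proof}

\begin{example}
Take $k=3$ and $a_1=a_2=a_3=384$. Then $M=1152$, $s=4$ and $es=28$, and we can use $q=128$. We get $b=(389,393,401)$, and therefore
$$N(3,802)\geq2249 .$$
The complex value is $2404$. Stiefel--Whitney classes give the lower bound $1024$, and no argument with only two factors can give more than $1603$.
\end{example}

To treat spheres of arbitrary dimensions, we round down.

\begin{proof}[Proof of Theorem \ref{thm_BU}]
We may assume $N\geq1$. Put $\sigma:=k\log d\geq k$, and let $q$ be the power of two with $2^k\sigma<q\leq2^{k+1}\sigma$. Call an index $i$ \emph{large} if $d_i\geq2^k\sigma+1$. For large $i$, let $a_i\geq0$ be the largest multiple of $q$ with
\begin{equation}\label{eq_ai}
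2a_i+2^k\sigma+1\leq d_i .
\end{equation}
For the other indices put $a_i:=0$. In both cases $2a_i>d_i-1-5\cdot2^k\sigma$.

Renumber so that the large indices are $1,\dots,h$. Define $M$ and $s$ as in Proposition~\ref{prop_explicit}, and put $e:=2^h-1$. Since $\alpha(a_i)\leq\log(a_i+1)\leq\log d$, we have $s\leq\sigma$, and hence $es<q$. Using $\sigma\geq k\geq2$, we find
$$2(M-es)>d-k-5k2^k\sigma-2(2^k-1)\sigma\geq d-(5k+2)2^k\sigma\geq d-6k2^k\sigma\geq N .$$
In particular $M>es$, and so $h\geq1$. For $i\leq h$, inequality \eqref{eq_ai} shows that $b_i:=a_i+2^{i-1}s+1$ satisfies $2b_i-1\leq d_i$.

Given a multi-odd map, fix its last $k-h$ arguments, restrict the others to the spheres $S^{2b_i-1}$, and include $\R^N$ in $\R^{2(M-es)}$. The resulting map has a zero by Proposition~\ref{prop_explicit}, applied with $h$ factors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The upper bound is \eqref{eq_poly}. A nonsingular $k$-linear map restricts to a multi-odd map on $(S^{n-1})^k$ without zeros, so the lower bound follows from Theorem~\ref{thm_BU} with $d=k(n-1)$.

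If $k\leq\log n-3\log\log n$, then $2^k\leq n/(\log n)^3$, $k\leq\log n$ and $\log(kn)\leq2\log n$. The error term $6k^22^k\log(kn)$ is then at most $12kn/\log n$, which proves the uniform statement.
\end{proof}

\begin{remark}\label{rem_sharp}
Let $m=2^j-1$ with $j\geq2$. By \cite{Coh85}, the manifold $\RP^m$ immerses in $\R^{2m-j}$. Since $T\RP^m\oplus\R\cong\xi^{\oplus(m+1)}$, the bundle $\xi^{\oplus(m+1)}$ embeds in a trivial bundle of rank $2m-j+1$. This gives a multi-odd map $S^m\times S^m\to\R^{2m-j+1}$ without zeros. Composing with polynomial multiplication yields such a map $(S^m)^k\to\R^{km-j+1}$ for every $k\geq2$. So a logarithmic error term is necessary in Theorem~\ref{thm_BU}.
\end{remark}

\bigskip
\section{Many factors and pure spinors}\label{sec:spinors}

The Hurwitz--Radon construction needs a target of exponential dimension. For a good choice of the starting vector, however, all its values lie on a variety of small dimension. A general projection then reduces the target without creating zeros.

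We recall some facts from \cite[Chapter III]{Che54}. Let $U$ be a complex vector space of dimension $h$. The space $V:=U\oplus U^*$ acts on the exterior algebra $\Lambda U$ by
$$(v,\varphi)\cdot\psi:=v\wedge\psi+\iota_\varphi\psi ,$$
where $\iota_\varphi$ is contraction. The square of this operator is multiplication by $\varphi(v)$. A nonzero $\psi\in\Lambda U$ is a \emph{pure spinor} if its annihilator in $V$ has dimension $h$. Up to scaling, pure spinors correspond to maximal isotropic subspaces of $V$, and they form a complex projective variety of dimension $h(h-1)/2$.

The element $1$ is pure, since its annihilator is $U^*$. If $\varphi(v)\neq0$, then conjugation by the operator $(v,\varphi)$ preserves $V$, so this operator maps pure spinors to pure spinors.

\begin{proposition}\label{prop_spinor}
Let $m:=\lceil n/2\rceil$ and $h:=\min\{k,m\}$. Then
$$N(k,n)\leq h(2m-h-1)+2\leq m(m-1)+2 .$$
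\end{proposition}

\begin{proof}
We may assume $n=2m$, and we identify $\R^n$ with $\C^m$. For $v\in\C^m$, let $c(v)$ be the operator on $\Lambda\C^m$ given by the pair $(v,\langle\,\cdot\,,v\rangle)$, where the Hermitian product is linear in its first argument. The map $c$ is $\R$-linear and $c(v)^2=\|v\|^2$. Therefore
$$f(v_1,\dots,v_k):=c(v_1)\cdots c(v_k)\cdot1$$
is a nonsingular real $k$-linear map to $\Lambda\C^m$.

Let $v_1,\dots,v_k$ be nonzero, and choose a complex subspace $U\subset\C^m$ of dimension $h$ that contains them. Each $c(v_i)$ preserves $\Lambda U$ and acts on it as an element of $U\oplus U^*$ with nonzero square. So $f(v_1,\dots,v_k)$ is a pure spinor of $\Lambda U$.

Let $Y\subset\mathbb P(\Lambda\C^m)$ be the union of the varieties of pure spinors of $\Lambda U$ over all $U$ of dimension $h$. It is the image of a bundle of projective varieties over the Grassmannian. Hence it is a complex projective variety of dimension at most
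$$g:=h(m-h)+\tfrac12h(h-1).$$
Thus $g+1$ general complex linear forms have no common zero on $Y$. Composing $f$ with them gives a nonsingular map to $\C^{g+1}$. The real dimension of this space is $h(2m-h-1)+2$. For integers $h\leq m$, this expression is largest at $h=m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_many}]
For $m=\lceil n/2\rceil$ we have $m(m-1)\leq n^2/4$, so the upper bound follows from Proposition~\ref{prop_spinor}. For the lower bound, apply Theorem~\ref{thm_main} with $k=\lfloor\log n-3\log\log n\rfloor$.
\end{proof}

\begin{remark}
Proposition~\ref{prop_spinor} shows that for every $\epsilon>0$ and large $n$, the ratio $N(k,n)/(kn)$ stays bounded away from $1$ when $k\geq\epsilon n$. By Theorem~\ref{thm_main}, the ratio tends to $1$ when $k\leq(1-\epsilon)\log n$. We do not know where between these ranges the change occurs.
\end{remark}

\bigskip
\section{Bisections and typical ranks}\label{sec:applications}

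We begin with the mass partition problem, using the standard test map.

\begin{proof}[Proof of Theorem \ref{thm_bisect}]
For $v=(v^0,\dots,v^d)\in S^d$ and $p\in\R^d$, put $h_v(p):=v^0+v^1p_1+\dots+v^dp_d$. Given masses $\mu_1,\dots,\mu_N$, define $f\colon(S^d)^k\to\R^N$ by
$$f_j(v_1,\dots,v_k):=\int_{\R^d}\sign\big(h_{v_1}\cdots h_{v_k}\big)\,d\mu_j .$$
The zero set of each $h_{v_i}$ is a hyperplane or empty, so it has measure zero. By dominated convergence, $f$ is continuous. It is also multi-odd. If $N\leq kd-6k^22^k\log(kd)$, then $f$ has a zero by Theorem~\ref{thm_BU}. At such a zero, the nonconstant functions among the $h_{v_i}$ define at most $k$ hyperplanes that bisect every $\mu_j$.

For the upper bound, take uniform measures on $kd+1$ small balls whose centers are in general position. A hyperplane meets at most $d$ of the balls. So any $k$ hyperplanes miss one of them, and the corresponding mass is not bisected.
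\end{proof}

Next, we turn to tensors. An integer $r$ is a \emph{typical rank} of a format if the real tensors of rank $r$ form a set with nonempty interior. For $k=2$ the following criterion is due to Sumi, Miyazaki and Sakata \cite{SMS17}. The argument we give is that of Breiding, Eggleston and Rosana \cite{BER24}, which carries over to any number of factors.

\begin{proposition}\label{prop_typical}
Let $k,n\geq2$, $0\leq c<k(n-1)$ and $\ell:=n^k-c$. The set of typical ranks of $(\R^n)^{\otimes k}\otimes\R^\ell$ is $\{\ell\}$ if $c<N(k,n)$, and it is $\{\ell,\ell+1\}$ otherwise.
\end{proposition}

\begin{proof}
The $\ell$ slices of a general tensor span a general subspace $L\subset(\R^n)^{\otimes k}$ of codimension $c$. The rank of the tensor is the smallest number of rank-one tensors whose span contains $L$, as one sees by expanding the last factor in a basis (compare \cite[Theorem 2.4]{Fri12}).

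A general complex subspace of codimension less than $k(n-1)$ meets $\Sigma^\C$ in a smooth irreducible variety that spans the subspace. This follows from Bertini's theorem and \cite[Proposition 18.10]{Har92}. If the subspace is defined over $\R$ and the section has one real point, then the real points are Zariski dense in the section, so they span the subspace. Hence a general tensor has rank $\ell$ if and only if $L$ meets $\Sigma$.

Suppose that $L$ avoids $\Sigma$, so that $c\geq1$. The rational map $(L,p)\mapsto L+\langle p\rangle$, with $p\in\Sigma^\C$, dominates the Grassmannian of subspaces of codimension $c-1$. So for general $L$ and general $p\in\Sigma$, the previous paragraph applies to $L+\langle p\rangle$. This space contains the real point $p$, and therefore the rank is $\ell+1$.

The subspaces that meet $\Sigma$ transversally in some point form a nonempty open set, so $\ell$ is typical. The subspaces that avoid $\Sigma$ also form an open set. By \eqref{eq_segre}, it is nonempty exactly when $c\geq N(k,n)$.
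\end{proof}

Combining this with Theorems~\ref{thm_main} and~\ref{thm_many}, we see that the answer depends strongly on the order of the tensor.

\begin{corollary}
Consider the $k(n-1)$ formats in Proposition~\ref{prop_typical}.
\begin{enumerate}
\item Fewer than $6k^22^k\log(kn)$ of them have two typical ranks. For fixed $k$ and $n\to\infty$, their proportion tends to $0$.
\item At most $n^2/4+2$ of them have a single typical rank. If $k/n\to\infty$, the proportion with two typical ranks tends to $1$.
\end{enumerate}
\end{corollary}

\begin{thebibliography}{BBKK22}

\bibitem[Ast80]{Ast80}
L.~Astey. Geometric dimension of bundles over real projective spaces. \emph{Quart. J. Math. Oxford (2)}, 31:139--155, 1980.

\bibitem[BBKK22]{BBKK22}
P.~V.~M. Blagojevi\'c, A.~Dimitrijevi\'c Blagojevi\'c, R.~Karasev, and J.~Kliem. More bisections by hyperplane arrangements. \emph{Discrete Comput. Geom.}, 67:33--64, 2022.

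\bibitem[Beh39]{Beh39}
F.~Behrend. \"Uber Systeme reeller algebraischer Gleichungen. \emph{Compositio Math.}, 7:1--19, 1939.

\bibitem[BER24]{BER24}
P.~Breiding, S.~Eggleston, and A.~Rosana. Typical ranks of random order-three tensors. arXiv:2407.08371, 2024.

\bibitem[BH98]{BH98}
W.~Bruns and J.~Herzog. \emph{Cohen--Macaulay Rings}. Revised edition, Cambridge University Press, 1998.

\bibitem[BPS19]{BPS19}
L.~Barba, A.~Pilz, and P.~Schnider. Sharing a pizza: bisecting masses with two cuts. arXiv:1904.02502, 2019.

\bibitem[Che54]{Che54}
C.~Chevalley. \emph{The Algebraic Theory of Spinors}. Columbia University Press, 1954.

\bibitem[Coh85]{Coh85}
R.~L. Cohen. The immersion conjecture for differentiable manifolds. \emph{Ann. of Math. (2)}, 122:237--328, 1985.

\bibitem[Dav84]{Dav84}
D.~M. Davis. A strong non-immersion theorem for real projective spaces. \emph{Ann. of Math. (2)}, 120:517--528, 1984.

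\bibitem[Dav18]{Dav18}
D.~M. Davis. Bounds for higher topological complexity of real projective space implied by BP. Preprint, 2018.

\bibitem[Dri74]{Dri74}
V.~G. Drinfeld. Elliptic modules. \emph{Mat. Sb. (N.S.)}, 94(136):594--627, 1974.

\bibitem[Fri12]{Fri12}
S.~Friedland. On the generic and typical ranks of 3-tensors. \emph{Linear Algebra Appl.}, 436:478--497, 2012.

\bibitem[GS99]{GS99}
J.~P.~C. Greenlees and N.~P. Strickland. Varieties and local cohomology for chromatic group cohomology rings. \emph{Topology}, 38:1093--1139, 1999.

\bibitem[Har92]{Har92}
J.~Harris. \emph{Algebraic Geometry: A First Course}. Springer, 1992.

\bibitem[HK20]{HK20}
A.~Hubard and R.~Karasev. Bisecting measures with hyperplane arrangements. \emph{Math. Proc. Cambridge Philos. Soc.}, 169:639--647, 2020.

\bibitem[HKR00]{HKR00}
M.~J. Hopkins, N.~J. Kuhn, and D.~C. Ravenel. Generalized group characters and complex oriented cohomology theories. \emph{J. Amer. Math. Soc.}, 13:553--594, 2000.

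\bibitem[Hop41]{Hop41}
H.~Hopf. Ein topologischer Beitrag zur reellen Algebra. \emph{Comment. Math. Helv.}, 13:219--239, 1941.

\bibitem[JW85]{JW85}
D.~C. Johnson and W.~S. Wilson. The Brown--Peterson homology of elementary $p$-groups. \emph{Amer. J. Math.}, 107:427--453, 1985.

\bibitem[Lan76]{Lan76}
P.~S. Landweber. Homological properties of comodules over $MU_*(MU)$ and $BP_*(BP)$. \emph{Amer. J. Math.}, 98:591--610, 1976.

\bibitem[Mit84]{Mit84}
S.~A. Mitchell. A proof of the Conner--Floyd conjecture. \emph{Amer. J. Math.}, 106:889--891, 1984.

\bibitem[Par04]{Par04}
K.~R. Parthasarathy. On the maximal dimension of a completely entangled subspace for finite level quantum systems. \emph{Proc. Indian Acad. Sci. Math. Sci.}, 114:365--374, 2004.

\bibitem[RW80]{RW80}
D.~C. Ravenel and W.~S. Wilson. The Morava $K$-theories of Eilenberg--MacLane spaces and the Conner--Floyd conjecture. \emph{Amer. J. Math.}, 102:691--748, 1980.

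\bibitem[Sha00]{Sha00}
D.~B. Shapiro. \emph{Compositions of Quadratic Forms}. De Gruyter, 2000.

\bibitem[SMS17]{SMS17}
T.~Sumi, M.~Miyazaki, and T.~Sakata. Typical ranks for 3-tensors, nonsingular bilinear maps and determinantal ideals. \emph{J. Algebra}, 471:409--453, 2017.

\bibitem[Sti41]{Sti41}
E.~Stiefel. \"Uber Richtungsfelder in den projektiven R\"aumen und einen Satz aus der reellen Algebra. \emph{Comment. Math. Helv.}, 13:201--218, 1941.

\end{thebibliography}

\end{document}
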